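\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
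\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\tp}[1]{{}^t\!#1}

\begin{document}

\title[Non-critical values of $p$-adic standard $L$-functions]{Klingen Eisenstein Classes and Non-critical Values of $p$-adic Standard $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic regulator formula for the standard $L$-function of an ordinary Siegel cusp form of level one and arbitrary degree $n$. A Klingen Eisenstein series defines a class, independent of $p$, in the cohomology of the Siegel variety of degree $n+1$ relative to a boundary divisor. We show that the Bloch--Kato logarithm of the resulting extension is an explicit nonzero multiple of a value of the $p$-adic standard $L$-function outside its range of interpolation.
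\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The doubling method attaches a $p$-adic $L$-function to an ordinary holomorphic cusp form on a classical group. See \cite{BS,Liu,LR} for symplectic groups and \cite{Jin} for a uniform treatment that includes unitary and quaternionic groups. These functions are characterized by the critical values they interpolate. Perrin-Riou \cite{PR} predicts that their values at the remaining integers are $p$-adic regulators of extensions of motives. Formulas of this kind are the usual bridge from $p$-adic $L$-functions to Galois cohomology. We prove one for symplectic groups of every rank. The next three subsections describe its analytic side, its geometric side, and the formula itself.

\subsection{The $p$-adic $L$-function}

Fix $n\geq1$, an odd prime $p$ and an isomorphism $\overline{\Q}_p\cong\C$. Let $f$ be a Siegel cusp eigenform of degree $n$, level one and even weight $k\geq 2n+4$, with real algebraic Fourier coefficients. Put
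\[
t=nk-\frac{n(n+1)}{2}.
\]
We assume that $f$ is \emph{ordinary}, meaning that its $T(p)$-eigenvalue is a $p$-adic unit. Its Satake parameters $\alpha,\alpha_1,\dots,\alpha_n$ at $p$ can then be chosen so that
\begin{equation}\label{satake}
\alpha^2\alpha_1\cdots\alpha_n=p^t,\qquad \ord_p(\alpha)=0,\qquad \ord_p(\alpha_i)\geq k-n.
\end{equation}
The standard $L$-function $L(s,f)$ has degree $2n+1$, with parameters $1,\alpha_i^{\pm1}$ at $p$. Its modified Euler factor is
\begin{equation}\label{euler}
\cE(s)=(1-p^{-s})\prod_{i=1}^n(1-\alpha_ip^{-s})(1-\alpha_ip^{s-1}).
\end{equation}

The following function is that of B\"ocherer and Schmidt \cite{BS}. We repeat its construction because the main theorem depends on the exact normalization. Write $x$ for the identity character of $\Z_p^\times$ and $G(\chi)$ for the Gauss sum of $\chi$.

\begin{thm}\label{thmA}
(Proposition \ref{propL}) There is a unique function $\cL_f$ on the even characters $\kappa$ of $\Z_p^\times$ such that $(\kappa(1+p)-(1+p)^n)\cL_f(\kappa)$ is bounded analytic and
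\begin{equation}\label{interp}
\cL_f(x^k\chi)=G(\chi)^{n+1}\left(p^{(n+1)(k-n-1)}\alpha_1\cdots\alpha_n\right)^c\,\frac{L(k-n,f\times\overline\chi)}{L(k-n,f)}
\end{equation}
for every even Dirichlet character $\chi$ of conductor $p^c>1$.
\end{thm}

For an integer $a\equiv n+1\bmod 2$ with $a\neq1$, we set $L_p(f,a)=\cL_f(x^{n+1-a})$. From now on we fix an integer $s$ with
\begin{equation}\label{range}
n+3\leq s\leq k-n-1,\qquad s\equiv n+1\bmod 2.
\end{equation}
Then $-s$ is critical, and $L_p(f,-s)$ is a nonzero interpolated value. The integer $s$ is not critical, and $L_p(f,s)$ is defined only as a $p$-adic limit.

\subsection{The Eisenstein extension}\label{sec12}

Put
\[
g=n+1,\qquad d=\frac{g(g+1)}2,\qquad l=s+n+1,\qquad \nu=k-l .
\]
Let $Y$ be the Siegel variety of degree $g$ and full level $4$, and let $X$ be a smooth projective toroidal compactification with simple normal crossing boundary. Let $B\subset X$ be the boundary divisor at the standard cusp of rank one. Restriction to $B$ keeps the terms of a Fourier expansion $\sum\bc(T)q^T$ with $T_{gg}=0$.

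Let $\V$ be the local system on $Y$ of highest weight $(k-g-1,\dots,k-g-1,l-g-1)$. We study its $d$-th cohomology with compact support along $B$ and no condition along the rest of the boundary. Denote the de Rham realization by $H$ and the $p$-adic \'etale realization by $H_p$. Let $W\subset H$ and $W_p\subset H_p$ be the kernels of restriction to $H^d(Y,\V)$. This gives an extension of representations of $\mathrm{Gal}(\overline\Q/\Q)$,
\begin{equation}\label{ext}
0\longrightarrow W_p\longrightarrow H_p\longrightarrow H_p/W_p\longrightarrow0 .
\end{equation}

Let $\omega$ be the Hodge bundle and put $\cW_j=\Sym^j(\omega^\vee)\otimes(\det\omega)^k$. Sections of $\cW_j$ have Fourier coefficients in $\Sym^j(\C^g)$. We have $H=H^d(X,\cC(-B))$, where $\cC$ is the dual BGG complex. Its last differential is
\begin{equation}\label{theta}
\Theta:\cW_{\nu+2s}\longrightarrow\cW_\nu,\qquad y^{\nu+2s}q^T\longmapsto T[y]^s\,y^\nu q^T\qquad(y\in\C^g),
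\end{equation}
where $T[y]=\tp{y}Ty$. Let $\bu$ be the last basis vector of $\C^g$ and let $\partial:H^{d-1}(B,\cC)\to H$ be the connecting map. Modular forms of degree $n$ give classes
\[
\iota:M_k(\Gamma_n(4))\longrightarrow W,\qquad \iota(h)=\partial(h\,\bu^{\nu+2s}).
\]

Let $E_{f,s}\in H^0(X,\cW_\nu)$ be the level one Klingen Eisenstein series whose restriction to $B$ is $f\bu^\nu$. With $\tau=\mathrm{diag}[1_n,2]$, define an operator from level one to level $4$ by
\begin{equation}\label{flat}
\Big(\sum\bc(T)q^T\Big)^\flat=\sum\bc(T)q^T-2^\nu\sum\big(\tau^{-1}\bc(T)\big)q^{\tau T\tau}.
\end{equation}
Then $E_{f,s}^\flat$ vanishes along $B$, so it defines a class
\[
\Eis_{f,s}\in\Fil^{t+s}H\otimes\overline\Q .
\]
Neither $\iota$ nor $\Eis_{f,s}$ depends on $p$.

\subsection{The regulator formula}

Let $\varphi$ be the crystalline Frobenius on $H\otimes\overline\Q_p$. We normalize the Petersson product to be independent of the level. Our main result is the following.

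\begin{thm}\label{thmB}
(Proposition \ref{propeta}, Theorem \ref{main}) There is a unique linear functional $\eta_f$ on $H\otimes\overline\Q_p$ such that
\begin{equation}\label{eta}
\eta_f\circ\varphi=p^t\alpha^{-1}\eta_f,\qquad \eta_f(\iota(h))=\frac{\langle h,f\rangle}{\langle f,f\rangle}\quad\text{for all }h\in M_k(\Gamma_n(4)).
\end{equation}
Its value on the Eisenstein class is
\begin{equation}\label{formula}
\eta_f(\Eis_{f,s})=(-1)^{\frac{n(n+1)}2}\,(1-4^{-s})\,\frac{\cE(-s)}{\cE(s)}\cdot\frac{L_p(f,s)}{L_p(f,-s)} .
\end{equation}
Here $\cE(s)$, $\cE(-s)$ and $L_p(f,-s)$ are nonzero.
\end{thm}

The functional $\eta_f$ is the only $\varphi$-equivariant extension of $\eta_f|_W$ to $H$. The class $\Eis_{f,s}$ is the only lift to $\Fil^{t+s}H$ of its image in $H/W$. So the left side of \eqref{formula} is, up to the choice of sign convention, the Bloch--Kato logarithm of \eqref{ext} evaluated on this pair.

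\begin{cor}\label{corC}
If $L_p(f,s)\neq0$, then \eqref{ext} does not split, even after restriction to $\mathrm{Gal}(\overline\Q_p/\Q_p)$.
\end{cor}

We now compare this with earlier work. Extensions in the relative Eisenstein cohomology of Shimura varieties were introduced by Anderson and Harder \cite{Har}. For $n=0$ they are the Dirichlet motives studied by Huber and Kings \cite{HK}, and \eqref{formula} is a modular version of Coleman's formula for $p$-adic zeta values \cite{Col82}.

For $n=1$, regulator formulas for the symmetric square follow from those for Beilinson--Flach classes \cite{BDR,KLZ} together with Dasgupta's factorization \cite{Das}. Sangiovanni Vincentelli and Skinner have announced another construction for $n=1$, which uses Eisenstein classes on $\mathrm{Sp}_4$. It builds on work of Fukaya--Kato and Sharifi (see \cite{Sha} and \cite{LZ2}), and it is the closest in spirit to this paper. For $n=2$, Loeffler and Zerbes \cite{LZ1} prove a regulator formula for the spinor $L$-function. We know of no earlier formula for the standard $p$-adic $L$-function when $n\geq2$.

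As in \cite{BDP}, we compute the regulator by finding a $p$-adic primitive of a classical form. The model is Coleman's observation \cite{Col96} that the critical slope Eisenstein series of $\GL_2$ is an iterated derivative of an ordinary Eisenstein series of negative weight. Two things are needed to carry this out in higher degree. The first is a primitive of the Klingen series. We obtain it by pulling back a $p$-adic Siegel Eisenstein series of degree $2n+1$, and we identify its derivative with a local intertwining operator. The second is that the boundary value of a primitive is well defined. This is not formal when $n>0$, and we deduce it from Frobenius weights in rigid cohomology.

Theorem \ref{thmB} addresses the $p$-adic half of Perrin-Riou's prediction only. Remark \ref{final} lists what is left open.

Section \ref{sec2} recalls $p$-adic modular forms and defines the ordinary functional attached to $f$. Section \ref{sec3} computes the local integrals. Section \ref{sec4} constructs $\cL_f$ and the primitive. Section \ref{sec5} studies the cohomology of the ordinary locus, and Section \ref{sec6} proves Theorem \ref{thmB}.

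\section{Hecke Operators and $p$-adic Modular Forms}\label{sec2}

Write $G_r=\mathrm{Sp}_{2r}$ and
\[
\mm(A)=\begin{bmatrix}A&0\\0&\tp{A}^{-1}\end{bmatrix},\qquad \nn(S)=\begin{bmatrix}1&S\\0&1\end{bmatrix},\qquad w_r=\begin{bmatrix}0&-1_r\\1_r&0\end{bmatrix}.
\]
Let $P_r$ be the Siegel parabolic and $N_r$ its unipotent radical. All $p$-adic coefficients lie in a sufficiently large finite extension of $\Q_p$, which we omit from the notation.

\subsection{$p$-adic modular forms}\label{sec21}

We use the models over $\Z[1/2]$ with level structure $\mu_4^r\times(\Z/4)^r$, so that the standard cusp is rational. A $p$-adic modular form is a section, with $p$ inverted, of an automorphic bundle on the formal ordinary locus of the toroidal compactification. It has level one if it is invariant under $G_r(\Z/4)$. Classical forms with $\Gamma_0(p^j)$-level at $p$ are $p$-adic modular forms. Besides the $q$-expansion principle \cite[Chapter V]{FC}, we use three standard facts.

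\smallskip
(P1) The quotient by the canonical subgroup lifts Frobenius on the ordinary locus. Pullback and normalized trace give endomorphisms $V$ and $U$ of each automorphic sheaf, with $UV=1$. They preserve the integral structure and the ideal of each boundary divisor. On Fourier expansions, $Vq^T=q^{pT}$ and $U\sum\bc(T)q^T=\sum\bc(pT)q^T$.

(P2) On $p$-adic forms of a fixed algebraic weight, $e=\lim U^{j!}$ exists and has finite rank. Its image consists of overconvergent forms. Indeed, $U$ is compact on overconvergent forms \cite{AIP}, these forms are dense, and $U$ has norm at most one.

(P3) The operators $q^T\mapsto T_{ij}q^T$ are given by the canonical vector fields on the Igusa tower (see \cite{BN,Liu}). Hence $\sum\bc(T)q^T\mapsto\sum Q(T)\bc(T)q^T$ preserves functions on the Igusa tower, for every continuous function $Q$ on symmetric matrices over $\Z_p$. If $Q$ is equivariant for a subgroup of $\GL_r(\Z_p)$ with values in a representation, the weight under that subgroup is tensored by this representation.

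\smallskip
A classical form generates a finite-dimensional $U$-module. The $\beta$-\emph{component} of a form means its projection to the generalized $\beta$-eigenspace of $U$. For a unit $\beta$ this makes sense for every $p$-adic form, by (P2).

\subsection{The ordinary functional}\label{sec22}

Let $\pi$ be the irreducible unitary representation of $G_n(\Q_p)$ generated by $f$. Since $T(p)\equiv U\bmod p$ on integral forms, $ef\neq0$.

The finite slope part of $\pi^{P_n(\Z_p)}$ is the space of $\GL_n(\Z_p)$-invariants in the Jacquet module of $\pi$ \cite{Cas}. Each Hecke eigensystem of $\GL_n$ on this space corresponds to a choice of Satake parameters $\alpha,\alpha_1,\dots,\alpha_n$ for $f$. Choose one that occurs in the image of $e$. The operators $q^T\mapsto q^{AT\tp{A}}$, summed over a double coset of integral matrices $A$, preserve integrality, and their Hecke polynomial is $\prod_i(1-p^{n-k}\alpha_iz)$. This gives \eqref{satake}.

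The roots of the spinor polynomial of $f$ are $\alpha\prod_{i\in I}\alpha_i$ for $I\subset\{1,\dots,n\}$, so $\alpha$ is the only unit among them. Thus $e\pi^{P_n(\Z_p)}$ is the line spanned by $ef$, and $Uef=\alpha ef$.

For a classical form $h$ of weight $k$ and level $\Gamma_0(p^j)$, put
\[
\lambda(h)=\frac{\langle eh,ef\rangle}{\langle ef,ef\rangle}.
\]
Then $\lambda(f)=1$, $\lambda(Uh)=\alpha\lambda(h)$, and $\lambda$ kills the forms orthogonal to $\pi$. We extend $\lambda$ in three ways.

First, we extend it to all $p$-adic forms of level one and weight $k$, in such a way that $\lambda(h)$ depends only on the $\alpha$-component of $h$. Any such extension will do. Second, we extend it to level $4$ by averaging over $G_n(\Z/4)$. Then
\begin{equation}\label{lampet}
\lambda(h)=\langle h,f\rangle/\langle f,f\rangle\qquad\text{for }h\in M_k(\Gamma_n(4)).
\end{equation}
Third, we extend it to $\pi$ by averaging over $P_n(\Z_p)$. The resulting functional factors through the Jacquet module, and
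\begin{equation}\label{zonal}
\lambda(\pi(\mm(A))f)=|\det A|^{\frac{n+1}2}\Omega(A).
\end{equation}
Here $\Omega$ is the zonal spherical function on $\GL_n(\Q_p)$ with parameters $\alpha_1^{-1},\dots,\alpha_n^{-1}$.

Finally, unitarity gives $|\alpha_i|\leq p^n$ for the complex absolute value. Together with \eqref{satake} and \eqref{range}, this shows that $\cE(s)\cE(-s)\neq0$.

\section{The Non-archimedean Local Integrals}\label{sec3}

In this section all groups are taken over $\Q_p$, and $\psi$ is the standard additive character. We write $\zeta_p(a)=(1-p^{-a})^{-1}$.

\subsection{The local sections}

Let $r\in\{n,n+1\}$ and $m=r+n$, and embed $G_r\times G_n$ in $G_m$ block diagonally. We write a symmetric matrix of size $m$ as
\begin{equation}\label{blocks}
T=\begin{bmatrix}T_1&R/2\\ \tp{R}/2&T_2\end{bmatrix},
\end{equation}
with $T_1$ of size $r$ and $T_2$ of size $n$. For $T$ of size $2n$, let $T\perp0$ be the matrix of size $2n+1$ obtained by inserting a zero row and column in position $g$.

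Let $I_m(a,\xi)$ be the space of smooth functions $\ff$ on $G_m$ with
\[
\ff(\mm(A)\nn(S)h)=\xi(\det A)|\det A|^a\,\ff(h).
\]
We omit $\xi$ when it is trivial. For $\mathrm{Re}(a)>m$ the integral
\[
B_\ff(T)=\int\ff(w_m\nn(S))\,\psi(-\tr\,ST)\,dS
\]
converges absolutely, and $B_\ff$ determines $\ff$. Let $\Phi$ be the characteristic function of the set of integral $T$ with
\[
T_2\equiv0\bmod p,\qquad \mathrm{rank}(R\bmod p)=n .
\]
We use the following sections.
\begin{itemize}
\item $\ff^0_{m,a}$ is the spherical section with value $\zeta_p(a)\prod_{i=1}^n\zeta_p(2a-2i)$ at $1$.
\item $\ff^\Phi_{m,a}$ is the section supported in the big cell with $B_\ff=\Phi$.
\item For $\chi$ even of conductor $p^c>1$, $\ff^\chi_{2n,a}\in I_{2n}(a,\xi)$ is the section supported in the big cell with $B_\ff(T)=\Phi(T)\chi(\det R)$. Here $\xi(p)=1$ and $\xi=\chi$ on $\Z_p^\times$.
\end{itemize}
All of them are invariant under $P_r(\Z_p)\times P_n(\Z_p)$.

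\subsection{The doubling integral}

Put $\delta=w_{2n}\nn\left(\left[\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right]\right)$. The stabilizer $\Delta$ of $P_{2n}\delta$ in $G_n\times G_n$ is the graph of an automorphism $\dagger$ of $G_n$. This automorphism sends $\mm(A)$ to $\mm(\tp{A}^{-1})$ and exchanges $N_n$ with its opposite. There is a $\Delta$-invariant pairing on $\pi\times\pi$, and we let $\mathbf 1$ be the dual generalized vector of $\pi\otimes\pi$. For $\mathrm{Re}(a)>2n$, the doubling integral is
\[
Z_0:I_{2n}(a,\xi)\to\pi\otimes\pi,\qquad Z_0(\ff)=\int_{\Delta\backslash G_n\times G_n}\ff(\delta y)\,y^{-1}\mathbf 1\,dy .
\]
Set $\cZ(\ff)=(\lambda\otimes\lambda)Z_0(\ff)$. The next proposition is a form of the calculations in \cite{BS,Liu,LR}. We include a proof because we need its constants to be independent of $a$.

\begin{prop}\label{proploc}
There are nonzero constants $C_0$ and $C$, independent of $a$ and $\chi$, such that for $\sigma=a-n$ with $\mathrm{Re}(\sigma)>n$,
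\begin{align*}
\cZ(\ff^0_{2n,a})&=C_0\,L(\sigma,\pi),\\
\cZ(\ff^\Phi_{2n,a})&=CC_0\,\cE(\sigma)L(\sigma,\pi),\\
\cZ(\ff^\chi_{2n,a})&=CC_0\,G(\chi)^n\big(p^{n(\sigma-1)}\alpha_1\cdots\alpha_n\big)^c .
\end{align*}
\end{prop}

\begin{proof}
The first formula is the unramified calculation \cite{PSR}, \cite[Proposition 4.1]{Jin}. For the other two, write $S=\left[\begin{smallmatrix}S_1&A\\ \tp{A}&S_2\end{smallmatrix}\right]$. If $A$ is invertible, then
\[
\ff\big(\delta\,(\mm(A)^{-1}\nn(S_1),\nn(S_2))\big)=\xi(\det A)|\det A|^{a}\,\ff(w_{2n}\nn(S)).
\]
These points form a dense open cell in $\Delta\backslash G_n\times G_n$, with invariant measure $|\det A|^{-n-1}dS_1\,d^\times\! A\,dS_2$. Consider the distribution
\[
F\longmapsto(\lambda\otimes\lambda)\int F(y)\,y^{-1}\mathbf 1\,dy
\]
on this cell. It is translation invariant in $S_1$ and $S_2$. In the variable $A$ it is bi-invariant under $\GL_n(\Z_p)$ and has the Hecke eigenvalues of $\lambda$. By \eqref{zonal}, it is integration against $C_1|\det A|^{(n+1)/2}\Omega(A)$ for some constant $C_1$.

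To see that $C_1\neq0$, let $K$ be the Siegel parahoric subgroup, and let $F$ be the characteristic function of the image of $K\times1$. This set lies in the cell by the Iwahori factorization. The integral is a positive multiple of $\sum v_i\otimes v_i^*$, taken over dual bases of $\pi^K$ and $\pi^{K^\dagger}$. The Hecke operators of $\mm(p1_n)$ on these two spaces are adjoint. On each space, $\lambda$ is a nonzero multiple of the projection to one generalized eigenspace. The two eigenspaces have the same eigenvalue and are lines. Hence $(\lambda\otimes\lambda)(\sum v_i\otimes v_i^*)\neq0$.

Now let $\ff$ be $\ff^\Phi_{2n,a}$ or $\ff^\chi_{2n,a}$. Its part with $\ord_p(\det A)\leq j$ has compact support in the cell. The remainder has level $p^{O(j)}$, and its image under $Z_0$ has norm at most $p^{O(j)-j\mathrm{Re}(a)}$. On $P_n(\Z_p)$-invariant vectors of level $p^j$, the functional $\lambda$ has norm $p^{O(j)}$, because $U^j$ lowers the level to $p$. So for $\mathrm{Re}(a)$ large, the contribution of the remainder tends to zero as $j\to\infty$. Integrating over $S_1$ and $S_2$ gives
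\[
\cZ(\ff)=C_1\int_{\GL_n}\widehat\Phi(A)\,\xi(\det A)\,\Omega(A)\,|\det A|^{\sigma+\frac{n-1}2}\,d^\times\! A,
\]
where $\widehat\Phi(A)=\int_{\GL_n(\Z_p)}\chi(\det R)\psi(\tr\,A\tp{R})\,dR$, with $\chi=1$ for $\ff^\Phi_{2n,a}$.

If $\chi=1$, the functional equation of Godement and Jacquet \cite{GJ} evaluates this integral as
\[
\prod_{i=1}^n\frac{1-\alpha_ip^{\sigma-1}}{1-\alpha_i^{-1}p^{-\sigma}}=\cE(\sigma)L(\sigma,\pi).
\]
If $\chi\neq1$, then $\widehat\Phi$ is supported on $p^{-c}\GL_n(\Z_p)$, where it equals $p^{-cn(n+1)/2}G(\chi)^n\overline\chi(\det p^cA)$. This gives the third formula. We put $C=C_1/C_0$ and continue analytically in $a$.
\end{proof}

\subsection{The intertwining operator}

Let $I$ be the representation of $G_g$ obtained by normalized induction from $|\cdot|^s\otimes\pi$ on the Klingen parabolic attached to the $g$-th coordinate. It is the local component at $p$ of the Klingen series $E_{f,s}$. We normalize $U^2$ on $I^{P_g(\Z_p)}$ so that it agrees with its action on Fourier expansions.

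Let $G_{2n}\subset G_{2n+1}$ be the subgroup that fixes the $g$-th hyperbolic plane. Define
\[
Z:I_{2n+1}(l)\longrightarrow I\otimes\pi,\qquad Z(\ff)(h)=Z_0\big(((h,1)\cdot\ff)|_{G_{2n}}\big),
\]
and put
\[
v^0=(1\otimes\lambda)Z(\ff^0_{2n+1,l}),\qquad v^\Phi=(1\otimes\lambda)Z(\ff^\Phi_{2n+1,l}).
\]

By Zharkovskaya's relation, the roots of the spinor polynomial of $E_{f,s}$ are those of $f$ and their products with $p^s$. By \eqref{satake}, and because $s<k-n$, exactly one root has valuation $s$, namely
\[
\beta=\alpha p^s .
\]
In particular, the generalized $\beta^2$-eigenspace of $U^2$ in $I^{P_g(\Z_p)}$ has dimension at most one.

\begin{prop}\label{propslope}
The vectors $v^\Phi$ and $C\cE(s)v^0$ have the same projection to this eigenspace.
\end{prop}

\begin{proof}
Let $\mathcal H_g\subset\mathcal H_{2n+1}$ be the Heisenberg radicals of the Klingen parabolics of $G_g$ and $G_{2n+1}$. Let $w_1$ be the Weyl element in the $g$-th coordinate. Consider the convergent intertwining integral
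\[
(Mv)(h)=\int_{\mathcal H_g}v(w_1uh)\,du ,
\]
and put $\mu(v)=\lambda((Mv)(1))$. On the representation induced from $|\cdot|^z\otimes\pi$, evaluation at $1$ takes $U^2$ to $p^{s-z}U^2$. As $Mv$ lies in the one with $z=-s$, we have $\mu\circ U^2=\beta^2\mu$. It therefore suffices to show that $\mu(v^0)\neq0$ and $\mu(v^\Phi)=C\cE(s)\mu(v^0)$.

Let $\mathcal H'\subset\mathcal H_{2n+1}$ be the standard Lagrangian subgroup normalized by $P_{2n}$. Conjugation by $w_1$ carries it into $P_{2n+1}$. So
\[
(M'\ff)(y)=\int_{\mathcal H'\backslash\mathcal H_{2n+1}}\ff(w_1uy)\,du
\]
defines a $G_{2n}$-equivariant map $M':I_{2n+1}(l)\to I_{2n}(l-1)$. The Lagrangian $\delta^{-1}\mathcal H'\delta$ is the graph of an anti-isometry between the two symplectic spaces of rank $2n$. It is therefore transversal to the first of them, and $\delta\mathcal H_g\delta^{-1}$ maps bijectively to $\mathcal H'\backslash\mathcal H_{2n+1}$. Since $G_{2n}$ commutes with $w_1$ and $G_n\times G_n$ normalizes $\mathcal H_g$, Fubini's theorem gives
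\begin{equation}\label{fubini}
\mu\big((1\otimes\lambda)Z(\ff)\big)=\cZ(M'\ff),
\end{equation}
for a suitable Haar measure on $\mathcal H_g$.

On the big cell, $M'$ integrates $\ff(w_{2n+1}\nn(S))$ over the $g$-th row of $S$. Hence $B_{M'\ff}(T)=B_\ff(T\perp0)$. Since $\Phi(T\perp0)=\Phi(T)$, we get
\[
M'\ff^\Phi_{2n+1,l}=\ff^\Phi_{2n,l-1}.
\]
For $m=2n$ and $m=2n+1$, the Gindikin--Karpelevich formula reads
\[
B_{\ff^0_{m,a}}(0)=\zeta_p(a-m)\prod_{i=1}^n\zeta_p(2a-2m+2i-1).
\]
This takes the same value at $(m,a)=(2n+1,l)$ and $(2n,l-1)$. Since $M'\ff^0_{2n+1,l}$ is spherical, it equals $\ff^0_{2n,l-1}$. Now apply \eqref{fubini} and Proposition \ref{proploc} with $a=l-1$, that is, with $\sigma=s$.
\end{proof}

\section{Fourier Expansion of Eisenstein Series}\label{sec4}

\subsection{The pullback formula}

Let $m\in\{2n,2n+1\}$ and let $a>2n+2$ be even. Let $E^{(m)}_a$ be the level one Siegel Eisenstein series of degree $m$ and weight $a$, normalized to have constant term $2^{-n-1}\zeta(1-a)\prod_{i=1}^n\zeta(1+2i-2a)$. Its Fourier coefficient at $T$ is \cite{Kat}
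\begin{equation}\label{coef}
\begin{cases}
\prod_vF_v(T,v^{a-2n-2})&\text{if }\mathrm{rank}\,T=2n+1,\\[2pt]
\frac12L(1+n-a,\chi_T)\prod_vF_v(T,v^{a-2n-1})&\text{if }\mathrm{rank}\,T=2n.
\end{cases}
\end{equation}
Here $v$ runs over the primes. The polynomial $F_v(T,z)\in1+z\Z[z]$ comes from the Siegel series of the nondegenerate part of $T$, and $\chi_T$ is the discriminant character of that part. If $T$ has rank $2n$ and $\Phi(T)\neq0$, then this part is split and unimodular at $p$. In that case $\chi_T(p)=1$ and $F_p(T,z)=1$.

For $\ff\in I_m(l)$, let $E(\ff)$ be the holomorphic Eisenstein series of weight $l$ with section $\ff$ at $p$ and spherical sections elsewhere. We normalize it by $E(\ff^0_{m,l})=E^{(m)}_l$. If $\ff$ is supported in the big cell, only $T>0$ occur in its Fourier expansion.

Put $D(T)=4^n\det T$ and $\varepsilon=(-1)^{n(n+1)/2}$. For $T>0$ of size $2n+1$, the functional equation of the Siegel series \cite{Kat} and Hilbert reciprocity give
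\[
\prod_vF_v(T,v^{l-2n-2})=\varepsilon D(T)^s\prod_vF_v(T,v^{-l}).
\]
For $\ff=\ff^0_{2n+1,l}$ we have $B_\ff(T)=F_p(T,p^{-l})$. It follows that
\begin{equation}\label{bigcell}
E(\ff^\Phi_{2n+1,l})=\varepsilon\sum_{T>0}\Phi(T)D(T)^s\prod_{v\neq p}F_v(T,v^{-l})\,q^T .
\end{equation}

For $R$ of size $g\times n$, let $\rho(R)$ be the vector of its signed maximal minors, so that $\tp{R}\rho(R)=0$. By \cite{Ib}, there is a polynomial $Q(T)$ with values in $\Sym^\nu(\C^g)$ such that
\[
\cD:\ q^T\longmapsto Q(T)\,q_1^{T_1}q_2^{T_2}
\]
is equivariant for $G_g(\R)\times G_n(\R)$, from weight $l$ to weight $\cW_\nu\boxtimes\det^k$. On $T_2=0$, equivariance forces $Q(T)$ to be a multiple of $\rho(R)^\nu$. This multiple is nonzero, since a nonzero pluriharmonic polynomial does not vanish identically on the null cone. We normalize $Q$ so that
\begin{equation}\label{lead}
Q(T)=\rho(R)^\nu\qquad\text{when }T_2=0 .
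\end{equation}
For $T$ of size $2n$ we have $Q(T\perp0)=Q_0(T)\bu^\nu$. The polynomial $Q_0$ defines B\"ocherer's operator $\cD_0$, and $Q_0(T)=(\det R)^\nu$ when $T_2=0$.

Let $\Kl$ be the $G_g(\Q_p)$-equivariant map that sends a vector of $I$ to the corresponding holomorphic Klingen series. The pullback formula \cite{Gar,Bo,PSR,Sh} states that the projections to $\pi$ in the second variable are
\begin{equation}\label{pull}
\begin{aligned}
\cD_0E(\ff)&\longmapsto A_l\,L^{(p)}(l-n,f)\,Z_0(\ff)&&(m=2n),\\
\cD E(\ff)&\longmapsto A_l\,L^{(p)}(l-n,f)\,(\Kl\otimes1)Z(\ff)&&(m=2n+1).
\end{aligned}
\end{equation}
Here $A_l$ is a nonzero constant independent of $\ff$, and $L^{(p)}$ omits the Euler factor at $p$. The first line also holds for the series with character $\overline\chi$, with the same $A_l$ and with $L(l-n,f\times\overline\chi)$. All series converge absolutely, because $l>2n+2$. In particular
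\[
\Lambda_l:=(\lambda\otimes\lambda)\cD_0E_l^{(2n)}\neq0 .
\]
Comparing restrictions to $B$, we obtain
\begin{equation}\label{kling}
(1\otimes\lambda)\cD E^{(2n+1)}_l=\Lambda_lE_{f,s}.
\end{equation}
This also shows that $E_{f,s}$ has algebraic Fourier coefficients.

We shall use the following remark repeatedly.

\begin{rem}\label{T2}
Let $\bc(T)$ be bounded, and let $Q'$ and $Q''$ be continuous functions that agree on $T_2=0$. Suppose that $\sum Q'(T)\bc(T)q_1^{T_1}q_2^{T_2}$ and $\sum Q''(T)\bc(T)q_1^{T_1}q_2^{T_2}$ are $p$-adic forms of weight $k$ in the second variable. Then they have the same image under $1\otimes\lambda$. Indeed, the powers of $1\otimes U$ send their difference to zero, and $\lambda=\lambda\circ e$.
\end{rem}

\subsection{The $p$-adic $L$-function}

Let $\kappa$ be an even character of $\Z_p^\times$. For $T\geq0$ with $\Phi(T)\neq0$, put
\[
\bc_\kappa(T)=
\begin{cases}
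\prod_{v\neq p}F_v(T,\kappa(v)v^{-2n-2})&\text{if }\mathrm{rank}\,T=2n+1,\\[2pt]
\frac12\cL_T(\kappa)\prod_{v\neq p}F_v(T,\kappa(v)v^{-2n-1})&\text{if }\mathrm{rank}\,T=2n.
\end{cases}
\]
Smaller ranks do not occur. Here $\cL_T$ is the Kubota--Leopoldt function with $\cL_T(x^a\chi)=L^{(p)}(1+n-a,\chi\chi_T)$ for $a>n$.

After multiplication by $\kappa(1+p)-(1+p)^n$, every $\bc_\kappa(T)$ lies in the Iwasawa algebra. Let $a_0\neq n$ be an even integer, and let $a\to+\infty$ with $x^a\to x^{a_0}$. Then the coefficients \eqref{coef} converge to $\bc_{x^{a_0}}(T)$, uniformly on the support of $\Phi$. By (P3), the series $\sum\Phi(T)\bc_\kappa(T)q^T$ is therefore a function on the Igusa tower for $\kappa=x^{a_0}$. By density the same holds for every $\kappa$ outside the polar set. It has weight $\kappa$ under $\GL_r(\Z_p)\times\GL_n(\Z_p)$.

In degree $2n$, it follows that
\[
\mathbf F_\kappa=\sum_T\Phi(T)\,\bc_\kappa(T)\,(\det R)^k\kappa(\det R)^{-1}\,q_1^{T_1}q_2^{T_2}
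\]
is a $p$-adic form of weight $k$ in both variables. Define
\begin{equation}\label{defL}
\cL_f(\kappa)=\frac{(\lambda\otimes\lambda)\mathbf F_\kappa}{C\Lambda_k}.
\end{equation}

\begin{prop}\label{propL}
The function $\cL_f$ satisfies Theorem \ref{thmA}. Moreover
\begin{equation}\label{crit}
L_p(f,-s)=\cE(-s)\,\Lambda_l/\Lambda_k\neq0 .
\end{equation}
\end{prop}

\begin{proof}
Boundedness follows from the continuity of $\lambda$. Uniqueness holds because a nonzero bounded function on a component of weight space has only finitely many zeros.

On the support of $\Phi$, the section $\ff=\ff^0_{2n,l}$ has $B_\ff(T)=\zeta_p(s+1)$, and $\bc_{x^l}(T)$ is $1-p^s$ times the coefficient of $E_l^{(2n)}$. Remark \ref{T2}, formula \eqref{pull} and Proposition \ref{proploc} give
\begin{align*}
(\lambda\otimes\lambda)\mathbf F_{x^l}&=(1-p^s)\,\zeta_p(s+1)\,(\lambda\otimes\lambda)\cD_0E(\ff^\Phi_{2n,l})\\
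&=(1-p^s)\,\zeta_p(s+1)\,C\cE(s+1)\Lambda_l=C\cE(-s)\Lambda_l .
\end{align*}
This proves \eqref{crit}.

Now let $\kappa=x^k\chi$ and $\sigma=k-n$. Apply the functional equations of the Siegel series and of $L(\cdot,\chi\chi_T)$. Since $\chi_T(p)=1$, they give
\[
\bc_\kappa(T)=G(\chi)\,p^{c(\sigma-1)}\chi(D(T))\cdot A\,D(T)^{\sigma-\frac12}L(\sigma,\overline\chi\chi_T)\prod_{v\neq p}F_v(T,\overline\chi(v)v^{-k}),
\]
where $A$ is the constant in the corresponding formula for $E_k^{(2n)}$. When $T_2=0$ we have $\chi(D(T))=\chi(\det R)^2$. By Remark \ref{T2},
\[
(\lambda\otimes\lambda)\mathbf F_\kappa=G(\chi)\,p^{c(\sigma-1)}\,(\lambda\otimes\lambda)\cD_0E(\ff^\chi_{2n,k}),
\]
where $\cD_0$ is now plain restriction. Formula \eqref{interp} follows from \eqref{pull} with $l=k$ and Proposition \ref{proploc}.
\end{proof}

\subsection{The $p$-adic primitive}

Let $E_\beta$ be the $\beta$-component of $E_{f,s}$, where $\beta=\alpha p^s$ as before. We identify a section $h\bu^{\nu+2s}$ on $B$ with the form $h$.

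\begin{prop}\label{propprim}
There is a $p$-adic form $F$ of level one and weight $\cW_{\nu+2s}$, equal to its own $\alpha$-component, such that
\[
\Theta F=E_\beta,\qquad \lambda(F|_B)=\varepsilon\,\frac{\cE(-s)}{\cE(s)}\cdot\frac{L_p(f,s)}{L_p(f,-s)} .
\]
\end{prop}

\begin{proof}
Put $\kappa=x^{n+1-s}$ and note that $(n+1-s)+(\nu+2s)=k$. By (P3), the following sum over $T$ of size $2n+1$ defines a $p$-adic form of weight $\cW_{\nu+2s}$:
\[
\mathbf G=(1\otimes\lambda)\sum_T\Phi(T)\,\bc_\kappa(T)\,\rho(R)^{\nu+2s}\,q_1^{T_1}q_2^{T_2}.
\]

We first restrict $\mathbf G$ to $B$. If $T\geq0$ has $g$-th diagonal entry zero, then $T=T'\perp0$. In that case $\rho(R)=\pm(\det R')\bu$, where $R'$ is the block of $T'$ in \eqref{blocks}. Since $\nu+2s$ is even, $\mathbf G|_B=(1\otimes\lambda)\mathbf F_\kappa$. By \eqref{defL},
\begin{equation}\label{bdry}
\lambda(\mathbf G|_B)=C\Lambda_kL_p(f,s).
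\end{equation}

Next we apply $\Theta$, which replaces $\rho(R)^{\nu+2s}$ by $T_1[\rho(R)]^s\rho(R)^\nu$. When $T_2=0$, expansion of the determinant gives
\[
D(T)=(-1)^nT_1[\rho(R)].
\]
The integer $ns$ is even. So by \eqref{lead} and Remark \ref{T2}, we may replace $T_1[\rho(R)]^s\rho(R)^\nu$ by $D(T)^sQ(T)$. The terms of rank $2n$ then vanish. For $T>0$ we have $\bc_\kappa(T)=\prod_{v\neq p}F_v(T,v^{-l})$. Comparing with \eqref{bigcell}, we find
\begin{equation}\label{dG}
\Theta\mathbf G=\varepsilon\,(1\otimes\lambda)\cD E(\ff^\Phi_{2n+1,l}).
\end{equation}
Thus $\Theta\mathbf G$ is a classical Klingen series. By \eqref{pull}, \eqref{kling} and Proposition \ref{propslope}, its part of $U$-slope $s$ is $\varepsilon C\cE(s)\Lambda_lE_\beta$.

By \eqref{theta} we have $\Theta U=p^{-s}U\Theta$. Since $\Theta$ is continuous,
\[
\Theta(e\mathbf G)=\lim_{j\to\infty}(p^{-s}U)^{j!}\,\Theta\mathbf G .
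\]
The right side is computed in a finite-dimensional space. As the limit exists, it is the part of slope $s$. The operator $\Theta$ maps the $\alpha'$-component to the $p^s\alpha'$-component for each unit $\alpha'$. Hence the $\alpha$-component $\mathbf G_\alpha$ of $\mathbf G$ satisfies
\[
\Theta\mathbf G_\alpha=\varepsilon C\cE(s)\Lambda_lE_\beta .
\]

Take $F=\varepsilon\,\mathbf G_\alpha/(C\cE(s)\Lambda_l)$. Restriction to $B$ commutes with $U$, so $\lambda(\mathbf G_\alpha|_B)=\lambda(\mathbf G|_B)$. The value of $\lambda(F|_B)$ now follows from \eqref{bdry} and \eqref{crit}.
\end{proof}

\section{The Cohomology of the Ordinary Locus}\label{sec5}

\subsection{Generalities}

We realize $\V$ in the cohomology of a power of the universal abelian scheme, where it has weight $t+s-d$. We use the following known results.

\smallskip
(G1) The logarithmic de Rham complex of $\V$ has the dual BGG complex $\cC$ as a filtered quasi-isomorphic direct summand, functorially for isogenies. The same holds after twisting by the ideal of $B$, and the Hodge spectral sequences degenerate. See \cite[VI.5]{FC}, and \cite[Section 6]{LLZ} for partial compact support.

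Each automorphic bundle in $\cC$ has a Hodge degree $h$, and $\Fil^i\cC$ is the sum of those with $h\geq i$. The Hodge degrees are the sums of subsets of $\{k-1,\dots,k-n,s\}$. In particular,
\begin{equation}\label{hodge}
\cC^d=\cW_\nu\ \text{ has }h=t+s,\qquad \cC^{d-1}=\cW_{\nu+2s}\ \text{ has }h=t,
\end{equation}
and every other summand has $h<t$.

The last differential multiplies the coefficient of $q^T$ by a nonzero $\GL_g$-equivariant polynomial in $T$. By Pieri's rule there is only one such polynomial up to a scalar. We normalize the identification $\cC^{d-1}=\cW_{\nu+2s}$ so that this differential is \eqref{theta}.

(G2) The representation $H_p$ is crystalline at $p$. Its filtered $\varphi$-module is $H\otimes\Q_p$, with the Hodge filtration and the log-crystalline Frobenius. The same holds for $H^d(Y,\V)$, compatibly with restriction. This is the comparison theorem with partial compact support \cite{Yam}, applied to the compactified fiber powers of \cite[VI.1]{FC}. See \cite{Roz} for the passage to automorphic coefficients. In particular, $W\otimes\Q_p$ is weakly admissible.

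(G3) For a smooth variety over $\mathbb F_p$, rigid cohomology is finite-dimensional. The weights of Frobenius are at least $i$ on $H^i_{\mathrm{rig}}$ and at most $i$ on $H^i_{\mathrm{rig},c}$ \cite{Ked}. Applied to the fiber powers, this shows that $H^i_{\mathrm{rig}}(Y',\V)$ has weights at least $i+t+s-d$ for every open $Y'\subset Y_{\mathbb F_p}$.

\smallskip
Let $\fX$, $\fY$ and $\fB$ be the formal ordinary loci of $X$, $Y$ and $B$. Their cohomology is taken with $p$ inverted unless we specify a lattice. The canonical lift of Frobenius computes $\varphi$, which acts on a summand of Hodge degree $h$ as $p^hV$. Define
\[
\Psi=p^{t-h}U\quad\text{on a summand of Hodge degree }h .
\]
This is a scalar multiple of the trace of Frobenius, so it is an endomorphism of the complexes $\cC$, $\cC(-B)$ and $\cC|_{\fB}$. It satisfies $\Psi\varphi=p^t$.

Put $\gamma=p^t/\alpha$. On any finite-dimensional $\varphi$-stable space of cohomology classes, the generalized $\gamma$-eigenspace of $\varphi$ is the generalized $\alpha$-eigenspace of $\Psi$. The same holds in the rigid cohomology of the ordinary locus, because the canonical subgroup overconverges.

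\subsection{Ordinary classes}

Let $\fS$ be one of $\fX$, $\fY$, $\fB$. A section of $\cC^{d-1}$ on $\fS$ is \emph{closed} if $\Theta$ kills it. Scale the standard lattices by powers of $p$ so that they form a subcomplex $\cC_0$ of $\cC$. Let $\cK$ be the truncation
\[
\cC_0^0\longrightarrow\cdots\longrightarrow\cC_0^{d-2}\longrightarrow\cK^{d-1}:=\ker\big(\Theta\,|\,\cC_0^{d-1}\big)
\]
on $\fS$. Then $H^{d-1}(\fS,\cC)=H^{d-1}(\fS,\cK)[1/p]$.

By \eqref{hodge}, $\Psi$ acts on $\cK^{d-1}$ as $U$ and is divisible by $p$ on all the other terms of $\cK$. Hence $\Psi^j$ induces a map of complexes $\cK\to(\cK^{d-1}/p^j)[1-d]$, and so a map
\[
J_j:H^{d-1}(\fS,\cK)\longrightarrow H^0(\fS,\cK^{d-1}/p^j).
\]
It commutes with restriction from $\fX$ to $\fY$ and $\fB$. It sends the class of a closed integral section $z$ to $U^jz\bmod p^j$.

\begin{lem}\label{lemexact}
Let $z$ be a closed section on $\fS$ with $Uz=\alpha z$. If the class of $z$ in $H^{d-1}(\fS,\cC)$ is zero, then $z=0$.
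\end{lem}

\begin{proof}
After scaling, $z$ is integral and its class in $H^{d-1}(\fS,\cK)$ is zero. Applying $J_j$ gives $\alpha^jz\equiv0\bmod p^j$ for every $j$, and $\alpha$ is a unit.
\end{proof}

\begin{lem}\label{lemweight}
We have $|\gamma|\leq p^{t/2}$.
\end{lem}

\begin{proof}
The cusp form $f$ defines a class in the compactly supported middle cohomology of the Siegel variety of degree $n$, with coefficients of highest weight $(k-n-1,\dots,k-n-1)$. By (G3), this group has weights at most $t$.

In the corresponding BGG complex, the last term has Hodge degree $t$ and all others have smaller degree. So the proof of Lemma \ref{lemexact} applies in top degree, and shows that $ef$ has a nonzero class on the ordinary locus. This class is the $\gamma$-component of the restriction of the class of $f$. Hence $\gamma$ is an eigenvalue of $\varphi$ on the compactly supported cohomology.
\end{proof}

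\begin{lem}\label{lemclosed}
A closed section $z$ on $\fX$ with $Uz=\alpha z$ is zero.
\end{lem}

\begin{proof}
By (P2), $z$ is overconvergent. It therefore defines a class in $H^{d-1}_{\mathrm{rig}}(Y^{\mathrm{ord}}_{\mathbb F_p},\V)$, on which $\varphi$ acts by $\gamma$. By (G3), the weights of this group are at least $t+s-1$, which exceeds $t$. By Lemma \ref{lemweight} the class is zero. So its image in $H^{d-1}(\fY,\cC)$ is zero, and Lemma \ref{lemexact} gives $z|_{\fY}=0$. Hence $z=0$.
\end{proof}

We can now show that the boundary value of a primitive is well defined. Consider the exact sequence
\begin{equation}\label{les}
H^{d-1}(\fX,\cC)\longrightarrow H^{d-1}(\fB,\cC)\stackrel{\partial}{\longrightarrow}H^d(\fX,\cC(-B)).
\end{equation}
Let $\mathcal B_\alpha$ be the space of closed sections on $\fB$ killed by a power of $U-\alpha$.

\begin{prop}\label{propinj}
The map $\partial$ is injective on $\mathcal B_\alpha$.
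\end{prop}

\begin{proof}
The kernel is stable under $U$, so it suffices to treat $z$ with $Uz=\alpha z$ and $\partial z=0$. By \eqref{les}, the class of $z$ is the restriction of a class $y$ on $\fX$. After scaling, this holds with coefficients in $\cK$. Then $\alpha^{-j}J_j(y)$ is a section of $\cK^{d-1}/p^j\subset\cC_0^{d-1}/p^j$ on $\fX$, and its restriction to $\fB$ is $z\bmod p^j$.

The formal scheme $\fX$ is proper over the affine ordinary locus of the minimal compactification. So $H^1(\fX,\cC_0^{d-1})$ is a Noetherian module, and its $p$-power torsion is killed by some $p^N$. Hence $p^N\alpha^{-j}J_j(y)$ lifts to a section $z_j\in H^0(\fX,\cC_0^{d-1})$.

Locally, $z_j$ is congruent modulo $p^j$ to a closed section. This property is preserved by $U$, and hence by $e$. Therefore
\[
\Theta(ez_j)\equiv0,\qquad (ez_j)|_{\fB}\equiv p^Nz\pmod{p^j}.
\]
By (P2), the $ez_j$ lie in a compact set. Any limit point is a closed ordinary form on $\fX$ that restricts to $p^Nz$. Its $\alpha$-component has the same two properties. By Lemma \ref{lemclosed}, $\alpha$ is not an eigenvalue of $U$ on closed ordinary forms, so this component is zero. Thus $z=0$.
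\end{proof}

\section{The Regulator Formula}\label{sec6}

We now write $H$ and $W$ for their extensions of scalars to our $p$-adic coefficient field. Let $\pr_\gamma$ be the projection to the generalized $\gamma$-eigenspace $H_\gamma$ of $\varphi$.

\subsection{The functional $\eta_f$}

\begin{lem}\label{lemfil}
We have $\Fil^{t+1}W=0$ and $\Fil^tW=\iota(M_k(\Gamma_n(4)))$. Moreover $H_\gamma\subset W$, and $\pr_\gamma\circ\iota$ maps $M_k(\Gamma_n(4))$ onto $H_\gamma$.
\end{lem}

\begin{proof}
A class in $\Fil^iW$ lifts to $H^d(X,\Fil^i\cC(-B))$. By degeneration, the lift vanishes in $H^d(X,\Fil^i\cC)$. Hence
\[
\Fil^iW=\partial H^{d-1}(B,\Fil^i\cC).
\]
By \eqref{hodge}, this is zero for $i=t+1$. For $i=t$ it is the image of the closed sections of $\cW_{\nu+2s}$ on $B$.

A section of $\cW_{\nu+2s}$ on $B$ is a vector-valued Jacobi form of index zero. It has polynomial growth in the abelian variable, so it is independent of that variable. Its transformation law then forces its values to be fixed by the unipotent radical of the stabilizer of the line $\C\bu$. So it has the form $h\bu^{\nu+2s}$ with $h\in M_k(\Gamma_n(4))$. Every such section is closed by \eqref{theta}. This proves the first assertion.

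The quotient $H/W$ embeds in $H^d(Y,\V)$, which has weights at least $t+s$. By Lemma \ref{lemweight}, $H_\gamma\subset W$.

View $H_\gamma$ as a quotient of the filtered $\varphi$-module $W$. All its slopes equal $t$, and all its Hodge jumps are at most $t$. For a quotient of a weakly admissible module, the sum of the Hodge jumps is at least the sum of the slopes. So every jump equals $t$, which means that $\Fil^tW$ maps onto $H_\gamma$.
\end{proof}

Let $\mathrm{res}:H\to H^d(\fX,\cC(-B))$ be restriction to the ordinary locus. It commutes with $\varphi$.

\begin{prop}\label{propeta}
There is a unique functional $\eta_f$ satisfying \eqref{eta}. If $y\in H$ and $\mathrm{res}(\pr_\gamma y)=\partial z$ with $z\in\mathcal B_\alpha$, then $\eta_f(y)=\lambda(z)$.
\end{prop}

\begin{proof}
A functional with $\eta\circ\varphi=\gamma\eta$ factors through $\pr_\gamma$. So uniqueness follows from Lemma \ref{lemfil}.

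For $h\in M_k(\Gamma_n(4))$ with $\alpha$-component $h_\alpha$, we have $\mathrm{res}(\pr_\gamma\iota(h))=\partial h_\alpha$. Let $y\in H$. By Lemma \ref{lemfil} and Proposition \ref{propinj}, there is a unique $z\in\mathcal B_\alpha$ with $\mathrm{res}(\pr_\gamma y)=\partial z$, and this $z$ has the form $h_\alpha$. Define $\eta_f(y)=\lambda(z)$.

Replacing $y$ by $\varphi y$ replaces $z$ by $p^tU^{-1}z$. Since $z$ is classical, this multiplies $\lambda(z)$ by $\gamma$. Finally, $\eta_f(\iota(h))=\lambda(h)$, which has the required value by \eqref{lampet}.
\end{proof}

\subsection{Proof of the formula}

\begin{thm}\label{main}
Formula \eqref{formula} holds.
\end{thm}

\begin{proof}
Up to a scalar, the second sum in \eqref{flat} is the translate by $\mm(\tau)$, which is a Hecke operator prime to $p$. So $\flat$ acts on $p$-adic forms of weights $\cW_\nu$ and $\cW_{\nu+2s}$. It commutes with $U$. It also commutes with $\Theta$, because $(\tau T\tau)[\tau^{-1}y]=T[y]$.

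On $\cC^d$ we have $\Psi=p^{-s}U$. Hence $\mathrm{res}(\pr_\gamma\Eis_{f,s})$ is the class of the $\beta$-component of $E_{f,s}^\flat$, which is $E_\beta^\flat$. Let $F$ be the form of Proposition \ref{propprim}. Then $E_\beta^\flat=\Theta(F^\flat)$, so by the definition of the connecting map,
\[
\mathrm{res}(\pr_\gamma\Eis_{f,s})=\partial\big(F^\flat|_{\fB}\big).
\]
Since $2^\nu\tau^{-1}\bu^{\nu+2s}=4^{-s}\bu^{\nu+2s}$, we have $F^\flat|_{\fB}=(1-4^{-s})F|_{\fB}$, and this section lies in $\mathcal B_\alpha$. Propositions \ref{propeta} and \ref{propprim} now give
\[
\eta_f(\Eis_{f,s})=(1-4^{-s})\,\lambda(F|_B)=\varepsilon\,(1-4^{-s})\,\frac{\cE(-s)}{\cE(s)}\cdot\frac{L_p(f,s)}{L_p(f,-s)}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By (G2), a local splitting of \eqref{ext} gives a retraction $r:H\to W$ that respects $\varphi$ and the filtration. Then $\eta_f\circ r$ satisfies \eqref{eta}, so it equals $\eta_f$. But $r(\Eis_{f,s})$ lies in $\Fil^{t+s}W=0$. Hence $\eta_f(\Eis_{f,s})=0$, and $L_p(f,s)=0$ by Theorem \ref{main}.
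\end{proof}

We close with the limits of the result.

\begin{rem}\label{final}
(1) We have not computed the archimedean regulator of \eqref{ext}, and we have not shown that the extension comes from a higher Chow cycle. Perrin-Riou's conjecture in full requires both.

(2) The classes $\iota(f)$ and $\Eis_{f,s}$ should belong to copies of the spinor motive $M_f$ and of $M_f(-s)$. The standard motive is a direct summand of $\mathrm{End}(M_f)$, which explains why the standard $L$-function appears. Our proof does not use this description, and we do not show that the other summands contribute nothing to the extension.

(3) We have assumed level one and scalar weight. The bound $s\geq n+3$ keeps every Eisenstein series in its range of absolute convergence. Smaller values of $s$ are not treated.

(4) One expects $L_p(f,s)\neq0$ in every case. We do not prove this. The analogous statement for the Kubota--Leopoldt zeta function is open.
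\end{rem}

\end{document}
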